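\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bs}{\backslash}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\ol}{\overline}
\newcommand{\tp}{\,{}^t\!}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
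\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{covol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\bigr)}

\title{\sc On the Global Sup-Norm of Siegel Hecke Eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $L^2$-normalized cuspidal Hecke eigenform of weight $k$ for
$\Sp_{2n}(\Z)$ has sup-norm $O(k^{n(3n+2)/8+\e})$. This saves a factor of
$k^{n/8}$ over the bound $k^{3n(n+1)/8}$, which is best possible for general
cusp forms. The result is unconditional and holds in every degree $n\ge 2$.
It rests on a power saving in the weight aspect for individual Fourier
coefficients.
\end{abstract}

\noindent 2010 Mathematics Subject Classification: 11F46 (11F30, 11F60, 11H55)

\noindent Keywords and Phrases: Siegel modular forms, sup-norm, Hecke operators,
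Fourier coefficients

\tableofcontents
\setlength{\parskip}{.1cm}

\section{Introduction}

Let $\Gamma$ be an arithmetic lattice in a semisimple Lie group $G$, and let
$\varphi$ be a cusp form on $\Gamma\bs G$ of $L^2$-norm $1$. The differential
equations satisfied by $\varphi$ bound its values in terms of its archimedean
parameters. The sup-norm problem asks for a power saving over this bound when
$\varphi$ is also an eigenfunction of the Hecke operators.

Iwaniec and Sarnak solved the problem for Maass forms on arithmetic surfaces
\cite{IS}. In higher rank, savings on fixed compact sets were obtained by Blomer
and Pohl \cite{BP}, Blomer and Maga \cite{BM}, and Marshall \cite{Ma}, among
others. When $\Gamma\bs G$ is not compact, the global problem is a separate one,
because the largest values may occur far out in the cusp. For $\GL(n)$, see the
lower bounds of Brumley and Templier \cite{BT} and the upper bounds of Blomer,
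Harcos and Maga \cite{BHM}.

This paper treats the global problem for holomorphic Siegel cusp forms of large
weight. Let $\cH_n$ be the Siegel upper half space, let $\Gamma=\Sp_{2n}(\Z)$,
and let $S_k(\Gamma)$ be the space of cusp forms of weight $k$. For
$F\in S_k(\Gamma)$ and $Z=X+iY\in\cH_n$, put
\[
\|F\|_\infty=\sup_{Z\in\cH_n}(\det Y)^{k/2}|F(Z)|,\qquad
\|F\|_2^2=\int_{\Gamma\bs\cH_n}|F(Z)|^2(\det Y)^{k-n-1}dX\,dY.
\]
The largest value of $(\det Y)^k|F(Z)|^2$ among unit vectors $F$ is the value at
$Z$ of the Bergman kernel. Das and Krishna \cite{DK} showed that the supremum of
this kernel is $\gg k^{3n(n+1)/4}$ for large even $k$. They conjectured a matching
upper bound, and proved it up to $k^\e$ when $n=2$. Kramer and Mandal \cite{KM}
obtained the upper bound in every degree. Thus
\begin{equation}\label{generic}
\|F\|_\infty\ll k^{3n(n+1)/8}\|F\|_2,
\end{equation}
and the exponent cannot be lowered for general $F$.

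For Hecke eigenforms of degree $1$, Xia \cite{X} showed that the exponent $3/4$ in
\eqref{generic} can be replaced by $1/4+\e$. Lifts from degree $1$ were studied by
Blomer \cite{Bl}. For the remaining eigenforms of degree $2$, Comtat,
Marzec-Ballesteros and Saha \cite{CMS} replaced $9/4$ by $5/4+\e$, assuming the
generalized Riemann hypothesis. Das and Krishna also proved a power saving on
fixed compact subsets of $\cH_2$. To our knowledge, no unconditional power saving
over \eqref{generic}, valid for all eigenforms, was known in any degree $n\ge2$.
We prove one in every degree, with an exponent that grows linearly in $n$.

\begin{theorem}\label{main}
Let $n\ge2$ and $\e>0$. Every Hecke eigenform $F\in S_k(\Gamma)$ satisfies
\[
\|F\|_\infty\ll_{n,\e}k^{\frac{3n(n+1)}8-\frac n8+\e}\,\|F\|_2.
\]
\end{theorem}

\noindent{\em Remarks:}

(1) For $n=2,3,4$, the exponents $\frac94,\frac92,\frac{15}2$ of \eqref{generic}
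become $2,\frac{33}8,7$.

(2) Lifts and non-lifts are treated alike. The proof uses one Hecke operator at
each prime $p\ll k^{n/4}$, and no information about its eigenvalue.

(3) We do not expect the exponent to be optimal; for non-lifts of degree $2$,
compare \cite{CMS}. The saving is made in the cusp, where \eqref{generic} is
attained. We obtain no improvement of the smaller bound $k^{n(n+1)/4}$ that holds
on fixed compact sets.\\

The bound \eqref{generic} is attained by forms whose mass is concentrated in a
few terms of the Fourier expansion
\begin{equation}\label{Fourier}
F(Z)=\sum_{T\in\cR_n}a(T)e^{2\pi i\tr TZ}.
\end{equation}
Here $\cR_n$ is the set of positive definite half-integral symmetric matrices. The
mass of the $T$-th term is $|\beta(T)|^2$, where
\begin{equation}\label{beta}
\beta(T)=\frac{\Gamma_n(\kappa)^{1/2}}{\det(4\pi T)^{\kappa/2}}\,a(T),\qquad
\kappa=k-\frac{n+1}2,
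\end{equation}
and $\Gamma_n(\kappa)=\pi^{n(n-1)/4}\prod_{j=0}^{n-1}\Gamma(\kappa-\frac j2)$. For
fixed $T$, every cusp form has $|\beta(T)|\ll\|F\|_2$. Theorem \ref{main} is
deduced from the following improvement.

\begin{theorem}\label{coef}
Let $n\ge2$ and $\e>0$. If $F\in S_k(\Gamma)$ is a Hecke eigenform, and
$T\in\cR_n$ has $\det T\le k^n$, then
\[
|\beta(T)|^2\ll_{n,\e}k^{-\frac n4+\e}(\det T)^{\frac{2n-1}4}\,\|F\|_2^2 .
\]
\end{theorem}

Two ideas enter the proof. The first is that an eigenform cannot have mass at $T$
alone. View $T$ as a quadratic lattice. For each good prime $p$, the Hecke relation
forces a comparable mass onto the sublattices of index $p$ and $p^2$
(Proposition \ref{local}). Different primes give different determinants, so these
masses add up. This is a form of the amplification principle of \cite{IS}, close
to the way Bourgain and Lindenstrauss use it in \cite{BL}. In degree $1$,
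Soundararajan \cite{So} used the Hecke relations to bound the mass high in the cusp.

The total mass is bounded on those lattices whose successive minima are all $O(k)$.
If every sublattice of index $p^2$ is to be of this kind, one needs
$p\ll k^{1/4}$, and the saving does not grow with $n$. The second idea is to ask
this only of a typical sublattice, which allows $p$ to be as large as $k^{n/4}$.
We bound the mass carried by lattices of any given shape (Proposition \ref{ms}),
and find that the loss is at most the $n$-th power of the usual height function on
the space of lattices. This is exactly the critical power for averages of the
height over sublattices (Proposition \ref{avg}). Our treatment of these averages
is in the spirit of Eskin, Margulis and Mozes \cite{EMM}.

It may help to compare this with \cite{X} and \cite{CMS}. Those papers express
$|\beta(T)|^2/\|F\|_2^2$ through values of $L$-functions, by the Rankin--Selberg
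method in degree $1$ and by the formula for Bessel periods in degree $2$. They then
need a lower bound for an adjoint $L$-function at $s=1$. No such expression is
known for a general eigenform of degree $n\ge3$. The argument below gives a smaller
saving in low degree, but it involves no $L$-functions.

\section{Siegel modular forms}

\subsection{Notation}

Fix $n\ge2$ and put $d=n(n+1)/2$. Implied constants may depend on $n$ and $\e$.
We fix $F\in S_k(\Gamma)$ with $\|F\|_2=1$, and let
\[
\Phi(Z)=(\det Y)^k|F(Z)|^2,
\]
which is $\Gamma$-invariant. Each space $S_k(\Gamma)$ is finite-dimensional, so in
both theorems we may assume that $k$ is large.

We write $A[M]=\tp MAM$. For positive definite matrices, $A\asymp A'$ means that
the two quadratic forms have bounded ratio. Let
$m_1(A)\le\cdots\le m_n(A)$ be the successive minima of the form $A[x]$ on $\Z^n$.
By Minkowski's theorem,
\[
m_1(A)\cdots m_n(A)\asymp\det A.
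\]
Every $A$ is $\GL_n(\Z)$-equivalent to a matrix $\diag(a_1,\dots,a_n)[u]$ with
$a_i\asymp m_i(A)$ and with $u$ upper triangular, unipotent and bounded. The latter
matrix is $\asymp\diag(a_1,\dots,a_n)$. Every $\Gamma$-orbit in $\cH_n$ contains a
point with $m_1(Y)\gg1$. See \cite[Chapter I]{Kl} for reduction theory.

A {\em class} is a $\GL_n(\Z)$-orbit $[T]$ in $\cR_n$. The number $|\beta(T)|$
depends only on $[T]$. For $T\in\cR_n$ we have $m_1(T)\ge1$, and the stabilizer
$\Aut(T)\subseteq\GL_n(\Z)$ has order $O(1)$.

\subsection{The mass of a Fourier coefficient}

For $T\in\cR_n$, the measure
\[
d\nu_T(Y)=\frac{\det(4\pi T)^\kappa}{\Gamma_n(\kappa)}\,
e^{-4\pi\tr TY}(\det Y)^{k-n-1}dY
\]
is a probability measure on the positive definite matrices. Parseval's formula gives
\begin{equation}\label{pars}
\Bigl(\int_{X\bmod1}\Phi(X+iY)\,dX\Bigr)\frac{dY}{(\det Y)^{n+1}}
=\sum_{T\in\cR_n}|\beta(T)|^2\,d\nu_T(Y).
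\end{equation}
Under $\nu_T$, the matrix $\frac{4\pi}\kappa T^{1/2}YT^{1/2}$ has the Wishart
distribution of the mean of $2\kappa$ independent matrices $x\tp x$, with $x$ a
standard Gaussian vector in $\R^n$. This distribution does not depend on $T$. By
the law of large numbers, for all large $k$,
\begin{equation}\label{conc}
\nu_T\Bigl(\Bigl\{Y\,\Big|\,\frac{2\pi}\kappa T\le Y^{-1}\le\frac{8\pi}\kappa T\Bigr\}\Bigr)
\ge\frac12 .
\end{equation}

\section{Mean square estimates}

In this section $F$ need not be an eigenform.

\subsection{Counting cosets}

Let $\Gamma_\infty\subseteq\Gamma$ be the subgroup of matrices whose lower left
$n\times n$ block is zero. For a tuple $r$ of real numbers $0<r_1\le\cdots\le r_n$, put
\[
V(r)=\prod_{1\le i\le j\le n}\max(1,r_ir_j).
\]

\begin{lemma}\label{count}
Let $C\ge1$ and $Z\in\cH_n$. The number of cosets $\g\in\Gamma_\infty\bs\Gamma$
such that
\[
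C^{-1}r_i^2\le m_i\bigl(\im(\g Z)^{-1}\bigr)\le Cr_i^2\qquad(1\le i\le n)
\]
is $O_C(V(r))$, uniformly in $Z$.
\end{lemma}

\begin{proof}
Let $B\subseteq\Sp_{2n}(\R)$ be the Borel subgroup of matrices
$\smat A*0{\tp A^{-1}}$ with $A$ upper triangular. Let $N$ be its unipotent radical,
$\ol N$ the opposite unipotent group, and $K$ the stabilizer of $iI_n$. We list the
last $n$ standard basis vectors in reverse order, and call the resulting basis
$e_1,\dots,e_{2n}$. In this basis $N$ is upper triangular and $\ol N$ is lower
triangular. Put
\[
a=\smat A00{A^{-1}},\qquad A=\diag(r_1^{-1},\dots,r_n^{-1}).
\]

Write $Z=g\cdot iI_n$. By reduction theory, each coset to be counted has a
representative $\g$ with $\g g\in Na'K$, where $a'$ is diagonal with entries
comparable to those of $a$. The set $B\ol N$ is open. Hence $K$ is covered by
finitely many sets $B_0\Omega k_0$, where $k_0\in K$, and $B_0\subseteq B$ and
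$\Omega\subseteq\ol N$ are fixed compact neighborhoods of $1$. It is therefore
enough to count, for one $k_0$, the representatives of the form
\[
\g g=u\,b\,v\,k_0\qquad(u\in N,\ v\in\Omega),
\]
where $b$ is diagonal and $(ba^{-1})^{\pm1}$ is bounded.

Let $\g$ and $\g'$ be two of them. We claim that if $av'v^{-1}a^{-1}$ is within
$\eta$ of the identity, for a sufficiently small $\eta=\eta(C)>0$, then
$\Gamma_\infty\g=\Gamma_\infty\g'$. Indeed,
\[
\g'\g^{-1}=u'hu^{-1},\qquad h=(b'a^{-1})(av'v^{-1}a^{-1})(ab^{-1}),
\]
and $h$ has bounded diagonal entries and off-diagonal entries $O_C(\eta)$. Let
$\xi=e_1\wedge\cdots\wedge e_n$, which is fixed by $N$. Expand $h\xi$ in the basis
$e_I$ of $\bigwedge^n\R^{2n}$, indexed by the $n$-element subsets $I$. Every
coefficient other than that of $\xi$ is $O_C(\eta)$. Among the $I$ with nonzero
coefficient, choose one with the largest sum of elements. Since $u'$ is upper
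triangular and unipotent, $e_I$ has the same coefficient in
$u'h\xi=\g'\g^{-1}\xi$. That coefficient is a nonzero integer, so for small $\eta$
we must have $I=\{1,\dots,n\}$. Then $\g'\g^{-1}\xi$ is a multiple of $\xi$, which
means that $\g'\g^{-1}\in\Gamma_\infty$. This proves the claim.

Let $O$ be a compact neighborhood of $1$ in $\ol N$ such that $O^{-1}O$ lies within
$\eta$ of $1$, and put $O_a=O\cap a^{-1}Oa$. By the claim, the sets $O_av$ attached
to distinct cosets are disjoint. They all lie in the compact set $O\Omega$. The
eigenvalues of $a$ on the Lie algebra of $\ol N$ are $r_ir_j$ for $i\le j$, and
$r_i/r_j\le1$ for $i<j$. In exponential coordinates one sees that $O_a$ has Haar
measure $\gg_CV(r)^{-1}$. The lemma follows.
\end{proof}

\subsection{Coefficients of a given shape}

\begin{proposition}\label{ms}
Let $C\ge1$. Then
\[
\sum_{[T]}|\beta(T)|^2\ll_CV(r),
\]
where the sum is over the classes with $C^{-1}kr_i^2\le m_i(T)\le Ckr_i^2$ for all $i$.
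\end{proposition}

\begin{proof}
Let $\cY$ be the set of $Y$ such that $C'^{-1}r_i^2\le m_i(Y^{-1})\le C'r_i^2$ for
all $i$. It is $\GL_n(\Z)$-invariant. By \eqref{conc}, we may choose $C'=C'(C)$ so
that $\nu_T(\cY)\ge\frac12$ for every $T$ in the sum. Let $J$ be the integral of
$\Phi$ over $\Gamma_\infty\bs\{X+iY\,|\,Y\in\cY\}$ against the invariant measure.
Folding onto $\Gamma\bs\cH_n$ and applying Lemma \ref{count}, we get
$J\ll_CV(r)\|F\|_2^2$. On the other hand, by \eqref{pars},
\[
J=\sum_{\text{all }[T]}\frac2{|\Aut(T)|}\,|\beta(T)|^2\,\nu_T(\cY).\qedhere
\]
\end{proof}

Taking $r_i=(m_i(T)/k)^{1/2}$ and keeping one term, we obtain the crude bound
\begin{equation}\label{crude}
|\beta(T)|^2\ll(\tr T)^d\qquad(T\in\cR_n).
\end{equation}
When $\det T\le k^n$, the loss can be expressed through the shape of $T$ alone. Define
\begin{equation}\label{omega}
\rho_i=\frac{m_i(T)^{1/2}}{(m_1(T)\cdots m_n(T))^{1/2n}},\qquad
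\omega(T)=\prod_{\rho_i>1}\rho_i^{\,n}=\prod_{\rho_i<1}\rho_i^{-n}.
\end{equation}
The two products agree because $\rho_1\cdots\rho_n=1$.

\begin{lemma}\label{ineq}
We have $V(\rho)\le\omega(T)$.
\end{lemma}

\begin{proof}
Put $x_i=\log\rho_i$. Suppose that $q$ of these numbers are positive, with sum $S$.
The others have sum $-S$. In $\log V(\rho)=\sum_{i\le j}\max(0,x_i+x_j)$, the pairs
of positive numbers contribute $(q+1)S$. For a fixed $x_i>0$,
\[
\sum_{x_j\le0}\max(0,x_i+x_j)=(n-q)x_i-\sum_{x_j\le0}\min(x_i,|x_j|)\le(n-q-1)x_i,
\]
since $\sum_{x_j\le0}|x_j|=S\ge x_i$. The total is at most $nS=\log\omega(T)$.
\end{proof}

\begin{corollary}\label{total}
We have
\begin{equation}\label{tot}
\sum_{[T]:\ \det T\le k^n}\frac{|\beta(T)|^2}{\omega(T)}\ll(\log k)^n .
\end{equation}
Moreover, if $\det T\le k^n$, then
\begin{equation}\label{triv}
|\beta(T)|^2\ll(\det T)^{(n-1)/2}.
\end{equation}
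\end{corollary}

\begin{proof}
If $\det T\le k^n$, then $r_i=(m_i(T)/k)^{1/2}\ll\rho_i$, so $V(r)\ll\omega(T)$ by
Lemma \ref{ineq}. Also $1\le m_i(T)\ll k^n$. Sort the classes into $O((\log k)^n)$
sets according to the dyadic sizes of the $m_i(T)$. By Proposition \ref{ms}, each
set contributes $O(1)$ to \eqref{tot}. In particular $|\beta(T)|^2\ll\omega(T)$.
At most $n-1$ of the $\rho_i$ are less than $1$, and each is
$\gg(\det T)^{-1/2n}$. This gives \eqref{triv}.
\end{proof}

\section{The Hecke operator and its action on lattices}

In this section and the next, $F$ is a Hecke eigenform, and we fix $T\in\cR_n$ with
\[
D=\det T\le k^n .
\]
Give $\Q^n$ the quadratic form $T[x]$, and put $L_0=\Z^n$. A lattice $L=M\Z^n$,
with $M\in\GL_n(\Q)$ and $\det M>0$, is {\em integral} if $T[M]\in\cR_n$. In that
case we write $a(L)$, $\beta(L)$ and $\omega(L)$ for the values at $T[M]$. They are
well defined, since $a(T[U])=a(T)$ for $U\in\SL_n(\Z)$. If $L$ is not integral, we
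put $a(L)=\beta(L)=0$.

\subsection{The Hecke relation}

For an odd prime $p$, let $t_p=\diag(p,1,\dots,1,p^{-1},1,\dots,1)\in\Sp_{2n}(\Q)$.
There is a number $\lambda_p$ such that
\begin{equation}\label{hecke}
\sum_{\g\in\Gamma\bs\Gamma t_p\Gamma}F|_k\g=p^n\lambda_pF .
\end{equation}
Here $(F|_k\g)(Z)=j(\g,Z)^{-k}F(\g Z)$, with $j$ the usual automorphy factor. The
action of the Hecke operators on Fourier coefficients is known in general
\cite{HW}. We prove the case that we need.

\begin{proposition}\label{rel}
Put $c=p^{-(n-1)/2}$. For each integral lattice $L$,
\begin{equation}\label{releq}
\lambda_p\beta(L)=c\sum_{[L:L']=p}\beta(L')+c\sum_{[L':L]=p}\beta(L')+g(L)\beta(L),
\end{equation}
where $|g(L)|\le1$.
\end{proposition}

\begin{proof}
Let $\Lambda=\Z^{2n}$, as row vectors. By the symplectic elementary divisor theorem,
$\Gamma\g\mapsto\Lambda\g$ identifies the cosets in \eqref{hecke} with the self-dual
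lattices $\Lambda'$ for which $\Lambda_1=\Lambda\cap\Lambda'$ has index $p$ in
$\Lambda$. Given $\Lambda_1$, these correspond to the $p$ lines other than
$\Lambda/\Lambda_1$ in $\Lambda_1^\vee/\Lambda_1\cong(\Z/p\Z)^2$. So there are
$p(p^{2n}-1)/(p-1)$ cosets.

After a change of basis we may suppose that $L=\Z^n$, with matrix $T$. Put
$\ell=(p^n-1)/(p-1)$. The following elements lie in $\Gamma t_p\Gamma$, in distinct
cosets. In each case $\det M>0$, and $S$ is integral and symmetric.
\begin{enumerate}
\item $\smat{M^{-1}}00{\tp M}\smat{I_n}S0{I_n}$, where $M\Z^n$ is one of the $\ell$
sublattices of index $p$, and $S$ runs through the $p^{n+1}$ classes modulo the
matrices $MS'\tp M$ with $S'$ integral and symmetric.
\item $\smat{M^{-1}}00{\tp M}$, where $M\Z^n$ is one of the $\ell$ lattices
containing $\Z^n$ with index $p$.
\item $\smat{I_n}{S/p}0{I_n}$, where $S$ is one of the $(p-1)\ell$ symmetric
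matrices of rank one modulo $p$.
\end{enumerate}
Their number is $\ell p(p^n+1)$, so the list is complete. Comparing $T$-th
coefficients in \eqref{hecke} gives
\[
p^n\lambda_pa(L)=p^{n+1-k}\sum_{[L:L']=p}a(L')+p^k\sum_{[L':L]=p}a(L')
+a(L)\sum_Se^{2\pi i\tr(TS)/p},
\]
where the last sum has $p^n-1$ terms. Passing from $a$ to $\beta$ multiplies the first
sum by $p^\kappa$ and the second by $p^{-\kappa}$. Both factors in front then become
$p^{(n+1)/2}$, and \eqref{releq} follows on dividing by $p^n$.
\end{proof}

\subsection{Sublattices and their overlattices}

Suppose now that $p\nmid2\det(2T)$. Let $\cL_1(p)$, $\cL_2(p)$ and $\cL_3(p)$ be the
sets of sublattices $L\subseteq L_0$ for which $L_0/L$ is isomorphic to $\Z/p\Z$,
$\Z/p^2\Z$ and $(\Z/p\Z)^2$, respectively. Then
\begin{equation}\label{sizes}
|\cL_1(p)|\asymp p^{n-1},\qquad|\cL_2(p)|\asymp p^{2n-2},\qquad
|\cL_3(p)|\asymp p^{2n-4}.
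\end{equation}
The quadratic space $L_0/pL_0$ is nondegenerate. For $L$ in one of the three sets,
let $\Pi(L)$ be the orthogonal complement of the image of $L$ in this space. It is a
line in the first two cases and a plane in the third. Let $\mu(L)$ be the number of
integral lattices that contain $L$ with index $[L_0:L]$.

\begin{lemma}\label{mult}
If $\Pi(L)$ is an anisotropic line, then $\mu(L)=1$. If $\Pi(L)$ is a totally
isotropic plane, then $\mu(L)\le2(p+1)$. In all other cases $\mu(L)\le3$.
\end{lemma}

\begin{proof}
We must count the self-dual $\Z_p$-lattices containing $L\otimes\Z_p$. Since $p$ is
odd, we can diagonalize and write $L\otimes\Z_p=U\perp R$, where $U$ is self-dual and
the form on $R$ is divisible by $p$. Every lattice to be counted is $U\perp R'$,
with $R'$ self-dual and $[R':R]\le p^2$. The rank of $U$ is the rank of the form on
$\Pi(L)^\perp$, so
\[
\rank R=\dim\Pi(L)+\dim\rad\Pi(L).
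\]

If $\rank R=1$, then $R'$ is unique.

Suppose $\rank R=2$. If $R\otimes\Q_p$ is anisotropic, then $R'$ is its unique maximal
integral lattice. Otherwise the self-dual lattices are
$\Z_pp^ax\oplus\Z_pp^{-a}y$ for $a\in\Z$, where $x,y$ is a hyperbolic pair. Two of
them meet in a sublattice of index $p^{|a-a'|}$, so at most three contain $R$.

Suppose $\rank R=3$. The discriminant of $R$ has valuation $4$, so
$R=R_1\perp\Z_pz$, where $R_1$ has two diagonal entries of valuation $1$ and $T[z]$
has valuation $2$. We have $R'\subseteq p^{-1}R_1\perp p^{-2}\Z_pz$. The values of the
form on $p^{-1}R_1$ have valuation at least $-1$. Hence the $z$-coordinate of any
vector in $R'$ lies in $p^{-1}\Z_p$. By self-duality $p^{-1}z\in R'$, and this vector
splits off. We are reduced to the case of rank $2$.

Finally, $\rank R=4$ exactly when $\Pi(L)$ is a totally isotropic plane. All four
diagonal entries then have valuation $1$, and $R'/R$ is a totally isotropic plane for
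the nondegenerate form $pT[x]$ on $p^{-1}R/R$. There are at most $2(p+1)$ such planes.
\end{proof}

\subsection{Propagation of mass}

\begin{proposition}\label{local}
If $p\nmid2\det(2T)$, then
\[
|\beta(T)|\ll\sum_{i=1}^3\frac1{|\cL_i(p)|^{1/2}}\sum_{L\in\cL_i(p)}|\beta(L)|
+\frac{D^{(n-1)/4}}p .
\]
\end{proposition}

\begin{proof}
Let $A_i$ denote the $i$-th term of the sum over $i$. No integral lattice contains
$L_0$ with index $p$. So \eqref{releq} for $L_0$ reads
\[
(\lambda_p-g(L_0))\beta(T)=c\sum_{L\in\cL_1(p)}\beta(L)\ll A_1 .
\]
This proves the proposition if $|\lambda_p|\ge2$.

Suppose $|\lambda_p|<2$. Multiply \eqref{releq} by $c$ and sum over $L\in\cL_1(p)$.
The terms involving $\lambda_p$ and $g(L)$ are $O(A_1)$. In the sum over sublattices,
each member of $\cL_2(p)$ occurs once, and each member of $\cL_3(p)$ occurs $p+1$
times. By \eqref{sizes}, this part is $O(A_2+A_3)$. Hence
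\[
c^2\sum_{L\in\cL_1(p)}\ \sum_{[L':L]=p}\beta(L')\ll A_1+A_2+A_3 .
\]
The terms with $L'=L_0$ add up to $c^2|\cL_1(p)|\beta(T)$, and $c^2|\cL_1(p)|\ge1$.
By Lemma \ref{mult}, another integral $L'$ exists only if the line $\Pi(L)$ is
isotropic, and then there are at most two. There are $O(p^{n-2})$ isotropic lines.
Each such $L'$ has determinant $D$, so by \eqref{triv} these terms contribute
$O(p^{-1}D^{(n-1)/4})$.
\end{proof}

\section{Bounds for Fourier coefficients}

For $P\ge2$, let $\Sb$ be the set of primes $p\in(P,2P]$ that do not divide $2\det(2T)$.

\subsection{The average height of a sublattice}

\begin{proposition}\label{avg}
For every $\e>0$,
\[
\sum_{p\in\Sb}\sum_{i=1}^3\frac1{|\cL_i(p)|}\sum_{L\in\cL_i(p)}\mu(L)\,\omega(L)
\ll P^{1+2\e}D^{\frac{n-1}2+\e}.
\]
\end{proposition}

\begin{proof}
Covolumes are taken with respect to $T$. Given $L$, let $j$ be the number of
$\rho_i<1$ in \eqref{omega}, or $j=1$ if there is none. Let $\Delta$ be the primitive
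sublattice of rank $j$ that contains vectors attaining the first $j$ minima of $L$.
By the inequalities of Hadamard and Minkowski,
\[
1\le\omega(L)\ll\Bigl(\frac{\vol(L)^{j/n}}{\vol(\Delta)}\Bigr)^n .
\]
The bound remains true with the exponent $n+\e$ in place of $n$.

From now on, $\Delta$ runs through the primitive sublattices of $L_0$ of rank
$j=j(\Delta)$, with $1\le j\le n-1$. The primitive sublattices of $L$ are the
$\Delta\cap L$. Write $[L_0:L]=p^f$ and $[\Delta:\Delta\cap L]=p^b$, so that
$0\le b\le f\le2$. Since $\vol(L)=p^fD^{1/2}$ and $D\gg1$,
\begin{equation}\label{omegasum}
\omega(L)\ll p^{2\e}D^{\frac{n-1}2+\e}\sum_\Delta\frac{p^{fj-bn}}{\vol(\Delta)^{n+\e}}.
\end{equation}
Let $\delta(\Delta)=2^j\vol(\Delta)^2$, which is a positive integer. We claim that,
for fixed $\Delta$,
\begin{equation}\label{claim}
\frac1{|\cL_i(p)|}\sum_{L\in\cL_i(p)}\mu(L)\,p^{fj-bn}\ll
\begin{cases}1&\text{if }p\nmid\delta(\Delta),\\ p&\text{if }p\mid\delta(\Delta).\end{cases}
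\end{equation}

A uniformly chosen $L\in\cL_i(p)$ is the kernel of a uniformly chosen surjection
$\phi$ from $L_0$ to the appropriate group of order $p^f$, and $p^b=|\phi(\Delta)|$.
A uniformly chosen homomorphism is surjective with probability $\gg1$, and its
restriction to the direct summand $\Delta$ is uniform. Hence $b=0$ has probability
$O(p^{-fj})$. If $f=2$, then $b=1$ has probability $O(p^{1-j})$, because there are at
most $p+1$ subgroups of order $p$. Without the factor $\mu(L)$, the contributions to
\eqref{claim} are therefore
\begin{equation}\label{three}
\begin{array}{ll}
O(1)&\text{from }b=0,\\
O(p^{\,j+1-n})&\text{from }(f,b)=(2,1),\\
O(p^{\,f(j-n)})&\text{from }b=f.
\end{array}
\end{equation}
All three are $O(1)$. By Lemma \ref{mult}, this proves the second case of
\eqref{claim}.

Suppose $p\nmid\delta(\Delta)$. It remains to consider those $L\in\cL_3(p)$ for which
$\Pi=\Pi(L)$ is totally isotropic, and to show that their contributions to
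\eqref{three} are $O(1/p)$. This is already so if $b=2$, or if $b=1$ and $j\le n-2$.
Let $W\subseteq L_0/pL_0$ be the orthogonal complement of the image of $\Delta$. It is
nondegenerate of dimension $n-j$, and $b=2-\dim(\Pi\cap W)$. If $b=1$ and $j=n-1$, then
$\Pi$ contains the anisotropic line $W$, which is impossible. If $b=0$, then $\Pi$ is a
plane in $W$. The proportion of isotropic lines in $W$ is $O(1/p)$, and hence so is the
proportion of totally isotropic planes. This proves \eqref{claim}.

The number of primes dividing $\delta(\Delta)$ is $O(\vol(\Delta)^{\e/2})$. By
\eqref{omegasum} and \eqref{claim}, the sum in the proposition is
\[
\ll P^{1+2\e}D^{\frac{n-1}2+\e}\sum_\Delta\vol(\Delta)^{-n-\e/2}.
\]
In a reduced basis of $L_0$ we have $T[x]\gg I_n[x]$, so the last sum is bounded by a
multiple of the same sum for the standard lattice $\Z^n$. That lattice has $O(H^n)$
primitive sublattices of rank $j$ and covolume at most $H$, by a theorem of Schmidt
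\cite{Sch}. Hence the sum converges.
\end{proof}

\subsection{Proof of Theorem \ref{coef}}

Take
\[
P=\tfrac12(k^n/D)^{1/4}.
\]
It suffices to prove, for each small $\e>0$, that
\begin{equation}\label{goal}
|\beta(T)|^2\ll k^{O(\e)}P^{-1}D^{(n-1)/2}.
\end{equation}
If $P\le k^\e$, this follows from \eqref{triv}. So assume that $P>k^\e$. Only
$O(\log k)$ primes divide $2\det(2T)$, and hence $|\Sb|\gg P/\log P$.

Every $L\in\cL_i(p)$ with $p\in\Sb$ has determinant at most $(2P)^4D=k^n$. We must
bound the number of these lattices that belong to one class $[T']$. The class
determines $p$, the index $[L_0:L]$, and $\mu(L)$. For each such $L$, choose an
isometry $\sigma$ from $(\Z^n,T')$ onto $L$, and extend it to $\Q^n$. There are at most
$\mu(L)$ possibilities for the lattice $\sigma^{-1}(L_0)$. Two isometries giving the same
lattice differ by an element of $\Aut(T)$. So the class occurs $O(\mu(L))$ times, and
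\eqref{tot} gives
\begin{equation}\label{second}
\sum_{p\in\Sb}\sum_{i=1}^3\sum_{L\in\cL_i(p)}\frac{|\beta(L)|^2}{\mu(L)\,\omega(L)}
\ll(\log k)^n .
\end{equation}

Now sum Proposition \ref{local} over $p\in\Sb$, and apply the Cauchy--Schwarz
inequality with the weights $\mu(L)\omega(L)$. By Proposition \ref{avg} and
\eqref{second},
\[
|\Sb|\,|\beta(T)|\ll\Bigl(P^{1+2\e}D^{\frac{n-1}2+\e}(\log k)^n\Bigr)^{1/2}+D^{(n-1)/4}.
\]
This gives \eqref{goal}, and proves Theorem \ref{coef}.

\section{Bounds for the sup-norm}

By reduction theory, it is enough to bound $\Phi(X+iY)$ when
\[
Y\asymp\diag(y_1,\dots,y_n),\qquad y_1\ge\cdots\ge y_n\gg1 .
\]
Fix such a point $Z$, and put $t_i=k/y_i$, so that $t_1\le\cdots\le t_n\ll k$.
Fix $\e\in(0,\frac12)$.

\subsection{Truncation of the Fourier expansion}

For $T\in\cR_n$, let $w_1,\dots,w_n$ be the eigenvalues of
$\frac{4\pi}\kappa Y^{1/2}TY^{1/2}$. Define
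\[
h(T)=\sum_{i=1}^n(w_i-1-\log w_i)\ge0,\qquad
\cW=\{T\in\cR_n\,|\,h(T)\le k^{\e-1}\}.
\]

\begin{proposition}\label{trunc}
We have
\[
\Phi(Z)\ll1+k^{3d/2}\Bigl(\prod_{i\le j}(t_it_j)^{-1/2}\Bigr)\,|\cW|\sum_{T\in\cW}|\beta(T)|^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{beta},
\[
(\det Y)^k|a(T)|^2e^{-4\pi\tr TY}
=\frac{(\kappa/e)^{n\kappa}}{\Gamma_n(\kappa)}(\det Y)^{(n+1)/2}\,|\beta(T)|^2e^{-\kappa h(T)}.
\]
The first factor on the right is $\asymp k^{d/2}$, by Stirling's formula. So
\eqref{Fourier} gives
\begin{equation}\label{abs}
\Phi(Z)^{1/2}\ll k^{d/4}(\det Y)^{(n+1)/4}\sum_{T\in\cR_n}|\beta(T)|\,e^{-\kappa h(T)/2}.
\end{equation}
We have $w-1-\log w\ge\frac w2-1$ for all $w>0$. Also
$\tr TY\asymp\sum_iT_{ii}y_i\gg y_1+\tr T$, because $T_{ii}\ge1$. Hence there is a
constant $c_0>0$ such that, for $T\notin\cW$,
\[
e^{-\kappa h(T)/2}\le e^{-\kappa h(T)/4}e^{-h(T)}\ll e^{-c_0k^\e}e^{-c_0(y_1+\tr T)/k}.
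\]
By \eqref{crude} and the bound $\det Y\ll y_1^n$, these $T$ contribute
$k^{O(1)}e^{-c_0k^\e}\ll1$ to \eqref{abs}, uniformly in $Y$. For the other terms, apply
the Cauchy--Schwarz inequality, and note that
$(\det Y)^{(n+1)/2}\asymp k^d\prod_{i\le j}(t_it_j)^{-1/2}$.
\end{proof}

\begin{lemma}\label{window}
Suppose $\cW$ is not empty. Then $t_1\gg1$, every $T\in\cW$ satisfies
$T\asymp\diag(t_1,\dots,t_n)$, and
\[
|\cW|\ll k^{O(\e)}\prod_{i\le j}\Bigl(1+\Bigl(\frac{t_it_j}k\Bigr)^{1/2}\Bigr),\qquad
\sum_{T\in\cW}|\beta(T)|^2\ll k^{O(\e)}.
\]
\end{lemma}

\begin{proof}
Put $\theta=k^{(\e-1)/2}$. For $T\in\cW$ we have $w_i=1+O(\theta)$ for all $i$.
Therefore $T\asymp kY^{-1}\asymp\diag(t_1,\dots,t_n)$, and
\begin{equation}\label{entries}
T_{ij}=\frac\kappa{4\pi}(Y^{-1})_{ij}+O\bigl(\theta(t_it_j)^{1/2}\bigr).
\end{equation}
This gives $t_1\gg T_{11}\ge1$ and the bound for $|\cW|$. Since
$m_i(T)\asymp t_i\ll k$, Proposition \ref{ms} shows that the sum of $|\beta(T)|^2$
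over the classes meeting $\cW$ is $O(1)$.

It remains to show that, for fixed $T\in\cW$, only $k^{O(\e)}$ matrices
$U\in\GL_n(\Z)$ satisfy $T[U]\in\cW$. We choose the columns $u_1,\dots,u_n$ in turn.
Suppose that $u_1,\dots,u_{j-1}$ are the first columns of some such $U$, and let
$\Delta$ be their span. Because $T[U]\asymp\diag(t_1,\dots,t_n)$, the form induced by
$T$ on $\Z^n/\Delta$ has minimum $\gg t_j$. Since $T[u_j]\ll t_j$, there are $O(1)$
choices for $u_j$ modulo $\Delta$. Two choices in the same coset differ by a vector
$v\in\Delta$. By \eqref{entries}, the inner product of $v$ with $u_i$ is
$O(\theta(t_it_j)^{1/2})$ for each $i<j$. The Gram matrix of $u_1,\dots,u_{j-1}$ is
$\asymp\diag(t_1,\dots,t_{j-1})$, so the coefficient of $u_i$ in $v$ is
\[
O\bigl(\theta(t_j/t_i)^{1/2}\bigr)=O(k^{\e/2}).
\]
Thus each column can be chosen in $k^{O(\e)}$ ways.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

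If $\cW$ is empty, then $\Phi(Z)\ll1$. Otherwise all $t_i\gg1$, and
Proposition \ref{trunc} and Lemma \ref{window} give
\begin{equation}\label{final}
\Phi(Z)\ll1+k^{3d/2+O(\e)}\prod_{i\le j}\Bigl((t_it_j)^{-1/2}+k^{-1/2}\Bigr)
\sum_{T\in\cW}|\beta(T)|^2 .
\end{equation}

Suppose first that $t_n\ge k^{1/2}$. The factor with $i=j=n$ is $O(k^{-1/2})$, the
$n-1$ factors with $i<j=n$ are $O(k^{-1/4})$, and the others are $O(1)$. The sum over
$\cW$ is $\ll k^{O(\e)}$. Hence
\[
\Phi(Z)\ll k^{\frac{3d}2-\frac{n+1}4+O(\e)}.
\]

Suppose next that $t_n<k^{1/2}$, and put $D=t_1\cdots t_n\gg1$. Then
$|\cW|\ll k^{O(\e)}$, and the product in \eqref{final} is $\asymp D^{-(n+1)/2}$. Each
$T\in\cW$ has $\det T\asymp D\le k^{n/2}$, so Theorem \ref{coef} applies. It gives
\[
\Phi(Z)\ll1+k^{\frac{3d}2-\frac n4+O(\e)}D^{-\frac{n+1}2+\frac{2n-1}4}
\ll k^{\frac{3d}2-\frac n4+O(\e)},
\]
since the exponent of $D$ is $-\frac34$.

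In both cases $\Phi(Z)\ll k^{3n(n+1)/4-n/4+O(\e)}$. Taking square roots proves
Theorem \ref{main}.

\begin{thebibliography}{EMM}

\bibitem[Bl]{Bl} V. Blomer, {\em On the size of Ikeda lifts}, Manuscripta Math. 148 (2015).

\bibitem[BHM]{BHM} V. Blomer, G. Harcos and P. Maga, {\em Analytic properties of
spherical cusp forms on $\GL(n)$}, J. Anal. Math. 140 (2020).

\bibitem[BM]{BM} V. Blomer and P. Maga, {\em Subconvexity for sup-norms of cusp forms
on $\operatorname{PGL}(n)$}, Selecta Math. 22 (2016).

\bibitem[BP]{BP} V. Blomer and A. Pohl, {\em The sup-norm problem on the Siegel modular
space of rank two}, Amer. J. Math. 138 (2016).

\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, {\em Entropy of quantum limits},
Comm. Math. Phys. 233 (2003).

\bibitem[BT]{BT} F. Brumley and N. Templier, {\em Large values of cusp forms on
$\GL_n$}, Selecta Math. 26 (2020).

\bibitem[CMS]{CMS} F. Comtat, J. Marzec-Ballesteros and A. Saha, {\em Bounds on Fourier
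coefficients and global sup-norms for Siegel cusp forms of degree $2$},
J. London Math. Soc. (2025).

\bibitem[DK]{DK} S. Das and H. Krishna, {\em Bounds for the Bergman kernel and the
sup-norm of holomorphic Siegel cusp forms}, Int. Math. Res. Not. (2024).

\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, {\em Upper bounds and asymptotics
in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[HW]{HW} J. Hafner and L. Walling, {\em Explicit action of Hecke operators on
Siegel modular forms}, J. Number Theory 93 (2002).

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, {\em $L^\infty$ norms of eigenfunctions of
arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[Kl]{Kl} H. Klingen, {\em Introductory lectures on Siegel modular forms},
Cambridge University Press, 1990.

\bibitem[KM]{KM} J. Kramer and A. Mandal, {\em Uniform sup-norm bounds on average for
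Siegel cusp forms}, preprint (2023).

\bibitem[Ma]{Ma} S. Marshall, {\em Upper bounds for Maass forms on semisimple groups},
preprint (2014).

\bibitem[Sch]{Sch} W. M. Schmidt, {\em Asymptotic formulae for point lattices of bounded
determinant and subspaces of bounded height}, Duke Math. J. 35 (1968).

\bibitem[So]{So} K. Soundararajan, {\em Quantum unique ergodicity for
$\SL_2(\Z)\bs\mathbb H$}, Ann. of Math. 172 (2010).

\bibitem[X]{X} H. Xia, {\em On $L^\infty$ norms of holomorphic cusp forms},
J. Number Theory 124 (2007).

\end{thebibliography}
\end{document}
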